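\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\e}{\epsilon}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Singularities of the complete Yamabe flow]{Singularities of the complete Yamabe flow with and without soliton models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Finite time singularities of the complete non-compact Yamabe flow have been expected to be modeled on Yamabe solitons. We show that this is false in general, and that the obstruction is exponential volume growth. On $\R^n$, $n\ge5$, we construct complete conformally flat solutions with a type I singularity, or a type II singularity of any power rate, none of whose non-flat blow-up limits is a soliton. They are built from shrinking breathers, whose existence rules out an analogue of Perelman's entropy. In the opposite direction, if the initial metric has bounded geometry and uniformly subexponential volume growth, then every finite time singularity has a shrinking soliton among its local blow-up limits.
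\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and preliminaries}

Let $(M,g_0)$ be a complete Riemannian manifold of dimension $n\ge3$. Hamilton's {\em Yamabe flow}
\be\label{YF}
\partial_t g=-R\,g
\ee
preserves the conformal class. If we write $g=v^{p-1}g_0$ and multiply time by a dimensional constant, it becomes the fast diffusion equation
\be\label{FDE}
(v^p)_t=\Delta_{g_0}v-\frac{n-2}{4(n-1)}R_{g_0}\,v,\qquad p=\frac{n+2}{n-2}.
\ee
On closed manifolds the convergence of the normalized flow to constant scalar curvature was studied by Chow \cite{Ch}, Ye \cite{Y}, Schwetlick and Struwe \cite{SS} and Brendle \cite{B}. Here we are concerned with singularities on non-compact manifolds.

We say that a metric has {\em bounded geometry} if its injectivity radius is positive and each $\nabla^j\Rm$ is bounded. All our solutions have bounded curvature on compact subintervals of $[0,T)$. The time $T<\infty$ is {\em singular} if the curvature is unbounded on $M\times[0,T)$.

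\begin{definition}
The singularity is of type I if $(T-t)\sup_M|\Rm|$ is bounded, and of type II otherwise. A Riemannian manifold $(N^n,g_\infty)$ is a blow-up limit if $Q_j\Phi_j^*g(t_j)\to g_\infty$ in $C^\infty_{\rm loc}$ for some $t_j\to T$, some $Q_j>0$, and some embeddings $\Phi_j$ into $M$ of open sets which exhaust $N$.
\end{definition}

The points and scales are arbitrary, and $N$ need not be complete. A {\em Yamabe soliton} is a metric satisfying
\be\label{sol}
(R-\rho)\,g=\tfrac12\mathcal L_Xg
\ee
for a vector field $X$ and a constant $\rho$. It is {\em shrinking} if $\rho>0$, {\em steady} if $\rho=0$, and {\em gradient} if $X$ is a gradient. Metrics of constant positive scalar curvature, such as the sphere and the cylinder, are gradient shrinkers with $X=0$.

In the Ricci flow, Perelman's monotonicity forces every type I singularity to have a non-flat gradient shrinker as a blow-up limit \cite{N,EMT}. No such formula is known for the Yamabe flow, but {\em solitons have been expected to model its singularities as well}; see \cite{CD,CDK} and, recently, \cite{Ma}. The evidence comes from conformally flat metrics on $\R^n$ with a cylindrical end. Daskalopoulos and Sesum \cite{DS1} and Daskalopoulos, King and Sesum \cite{DKS} found type I singularities modeled on shrinkers. Choi and Daskalopoulos \cite{CD} found type II singularities. Choi, Daskalopoulos and King \cite{CDK} produced each rate $(T-t)^{-1-\gamma}$, $\gamma>0$, with the steady soliton as the limit. Moreover, a complete locally conformally flat eternal solution with bounded positive Ricci curvature, on which $R$ attains its maximum, is a steady soliton \cite{DS2}. Ancient solutions which are not solitons do exist \cite{DPS,DPKS,CKM}, but those examples are compact and shrink to round points.

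Our first main result shows that the expectation is false, already for conformally flat metrics on $\R^n$.

\begin{thm}\label{thm-no}
Let $n\ge5$ and $\gamma\ge0$. There is a complete conformally flat solution of \eqref{YF} on $\R^n\times[0,T)$, of bounded geometry at each time, such that
\begin{enumerate}
\item[(i)] $R>0$ and $|\Rm|\le CR$;
\item[(ii)] $C^{-1}\le (T-t)^{1+\gamma}\sup|\Rm|(\cdot,t)\le C$;
\item[(iii)] no non-flat blow-up limit is a Yamabe soliton, gradient or not.
\end{enumerate}
\end{thm}

These metrics have exponential volume growth. Our second main result shows that this is the only way in which (iii) can occur. It assumes no symmetry, conformal flatness, curvature sign or blow-up rate.

\begin{thm}\label{thm-yes}
Let $n\ge3$, and let $(M,g_0)$ have bounded geometry and satisfy
\be\label{subexp}
\lim_{r\to\infty}\ \frac1r\,\ln\sup_{x\in M}\operatorname{vol}B(x,r)=0 .
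\ee
If the Yamabe flow starting at $g_0$ is singular at time $T<\infty$, then it has a blow-up limit, with $Q_j=(T-t_j)^{-1}$, of constant positive scalar curvature. The limit can be taken complete if $|\nabla^j\Rm|\le C_j(T-t)^{-1-j/2}$ for all $j\ge0$.
\end{thm}

The last condition holds for every locally conformally flat type I singularity, by Shi's derivative estimates applied to Chow's equation for the Ricci tensor \cite{Ch}. For type II singularities we do not claim completeness.

The solutions in Theorem \ref{thm-no} are obtained by closing up a {\em shrinking breather}.

\begin{thm}\label{thm-breather}
For $n\ge4$ there is a complete solution on $(\HH^2\times S^{n-2})\times(-\infty,0)$, of bounded geometry at each time, with $g(\Lambda t)=\Lambda g(t)$ for some $\Lambda>1$. It has a type I singularity at $t=0$ which satisfies {\rm(iii)}.
\end{thm}

A scale invariant quantity which is finite and monotone along this solution must be constant along it. Hence {\em there is no real valued, scale invariant functional on complete metrics of bounded geometry which is monotone under the Yamabe flow and stationary only on solitons}. We do not know whether (iii) can occur in dimension three.

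Finally, the soliton in Theorem \ref{thm-yes} cannot in general be found where the curvature is largest, even under rotational symmetry.

\begin{thm}\label{thm-rot}
Let $n\ge3$ and $\gamma>0$. There is a complete rotationally symmetric solution on $\R^n\times[0,T)$, of bounded geometry and linear volume growth at each time, which satisfies {\rm(i)} and {\rm(ii)} and has the following properties. No non-flat blow-up limit is a steady soliton, and no non-flat blow-up limit with $Q_j=\sup|\Rm|(\cdot,t_j)$ is a soliton of any kind.
\end{thm}

Let us indicate which ideas are borrowed. The $L^\infty$ spectrum of the hyperbolic Laplacian fills a parabolic region \cite{DST}, and Ji and Weber \cite{JW} used this phenomenon to find periodic orbits of shifted linear heat semigroups. The division into outer and inner regions, and the tail $(\ln|x|)^{-1/\gamma}$, come from \cite{CDK}. Unlike there, we have no soliton from which to build the inner barriers. Fowler solutions, which we use for Theorem \ref{thm-rot}, appear as extinction profiles on $\R^n\setminus\{0\}$ in \cite{JX}.

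For Theorem \ref{thm-yes} we localize the dual form of the monotone quotient of Berryman and Holland \cite{BH} (see \cite{BF}), in the spirit of the work on extended gradient systems in \cite{GS}. To deal with concentration we use a truncation argument as in \cite{L} and a counting argument similar to one in \cite{BS}.

\smallskip
The {\em outline of the paper} is as follows. Section \ref{sec-formal} explains the construction formally, and Section \ref{sec-not} fixes notation. Section \ref{sec-per} constructs the breather and proves Theorem \ref{thm-breather}. Sections \ref{sec-outer} and \ref{sec-inner} build barriers in the outer and inner regions. Section \ref{sec-shape} proves Theorems \ref{thm-no} and \ref{thm-rot}. Section \ref{sec-yes}, which is independent of the others, proves Theorem \ref{thm-yes}.

\section{Formal asymptotics}\label{sec-formal}

This section is only motivation. The complement of a line in $\R^n$ is conformal to $\HH^2\times S^{n-2}$, whose scalar curvature is $(n-1)\lambda$ with $\lambda=n-4$. For $n\ge5$ this product shrinks homothetically, say until $t=0$. In the time $\tau=-\ln(-t)$, the rescaled flow has the linearization
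\[
\lambda\psi_\tau=\Delta_{\HH^2}\psi+\lambda\psi .
\]
Solutions periodic in $\tau$ correspond to eigenfunctions with non-real eigenvalues, and on $\HH^2$ there are bounded ones. A Weierstrass type series gives one which is neither small nor almost symmetric on any large ball. We will perturb it to a solution of the nonlinear equation.

To obtain a smooth metric on $\R^n$, let $h$ be roughly the logarithm of the distance to the line. We arrange that the part of the breather at height $h$ vanishes at time $-\theta(h)$, where $\theta$ decreases to $0$. A cap then forms where $\theta(h)=|t|$, with curvature of order $1/|\theta'(h)|$. The choice $\theta=e^{-\kappa h}$ gives a type I singularity, and $\theta=h^{-1/\gamma}$ gives the rate $|t|^{-1-\gamma}$. Every point will be within a bounded number of curvature radii of a piece of the breather, and this excludes solitons.

\section{Notation and different scalings}\label{sec-not}

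Until Section \ref{sec-yes} the singular time is $t=0$. We take $k=1$ for Theorem \ref{thm-no} and $k=0$ for Theorem \ref{thm-rot}, and set
\[
\mu=\frac{n-2}2=\frac2{p-1},\qquad \nu=\mu-k>0,\qquad \lambda=2\nu .
\]
We write $f\asymp g$ if $f/g$ lies between two positive constants.

\subsection{Coordinates}
Let $x=(x',z)\in\R^{n-k}\times\R^k$ and $y=|x'|$. Then $\hat g=y^{-2}\delta_{ij}$ is the product metric on $\HH\times S^{n-k-1}$. Here $\HH$ is the hyperbolic half plane if $k=1$, and the line with coordinate $\ln y$ if $k=0$. Our functions are $O(n-k)$-invariant, and $\nabla$, $\Delta$ refer to $\HH$. Thus $|\nabla\ln y|=1$ and $\Delta\ln y=-k$.

With $w=y^\mu v$ we have $g=v^{p-1}\delta_{ij}=w^{p-1}\hat g$, and \eqref{FDE} reads
\be\label{B}
B[w]:=(w^p)_t-\Delta w+\mu\nu\,w=0 .
\ee
The function
\be\label{V}
V(x,\tau)=\Big(\frac\lambda p\,e^{-\tau}\Big)^{\frac1{p-1}}U(x,\tau),\qquad t=-e^{-\tau},
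\ee
solves \eqref{B} if and only if
\be\label{U}
\lambda U^{p-1}U_\tau=\Delta U+\frac\lambda{p-1}\,(U^p-U).
\ee

\subsection{The soliton equation}
Let $R_w$ be the scalar curvature of $w^{p-1}\hat g$. Consider the condition
\be\label{S}
R_w-\rho=Y\ln w\quad\text{for a constant $\rho$ and a Killing field $Y$ of $\HH$.}
\ee
It is preserved by isometries of $\HH$ and by multiplying $w$ by a constant. Positive smooth solutions of \eqref{FDE} on an analytic background are real analytic in space \cite{F}, so the next lemma applies to their time slices.

\begin{lemma}\label{lem-S}
Let $v>0$ be real analytic and $O(n-k)$-invariant on a connected invariant open set $\mathcal O\subset\R^n$. If $v^{p-1}\delta_{ij}$ satisfies \eqref{sol} on some open subset, then $w=y^\mu v$ satisfies \eqref{S}, with the same $\rho$, on all of $\mathcal O\cap\{y>0\}$.
\end{lemma}

\begin{proof}
The field $X$ is conformal. By Liouville's theorem, on a ball it has the form $a+bx+Ox+2(c\cdot x)x-|x|^2c$, with $O$ antisymmetric. The trace of \eqref{sol} is $R-\rho=\frac1n\operatorname{div}_gX$, and this extends to $\mathcal O$ by analyticity. After averaging over $O(n-k)$ we may assume that $O=0$ and $a,c\in\{0\}\times\R^k$. Then $X$ is a Killing field of $\HH$, and $\frac1n\operatorname{div}_gX=\frac{p-1}2X\ln w$.
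\end{proof}

\section{Construction of the breather}\label{sec-per}

Until the last paragraph of this section $k=1$. We write $Z=z+iy\in\HH$.

\begin{lemma}\label{lem-ell}
If $(\im\zeta)^2\ne\re\zeta$, then $\Delta+\zeta$ has a bounded right inverse on $L^\infty(\HH)$. There is also a linear map $f\mapsto\psi$, modulo constants, with $\Delta\psi=f$ and $\|\nabla\psi\|_\infty\le C\|f\|_\infty$.
\end{lemma}

\begin{proof}
Given $K$ with $(\Delta+\zeta)K=-\delta_i$, set
\be\label{conv}
\psi(Z)=-\int_\HH K\Big(\frac{Z-z'}{y'}\Big)f(z'+iy')\,\frac{dz'\,dy'}{y'^2}.
\ee
Taking the argument of $K$ as the variable of integration gives
\[
|\psi|\le\|f\|_\infty\int_\HH|K|\,\frac{dz\,dy}y .
\]
If the last integral is finite, then $(\Delta+\zeta)\psi=f$ by Fubini's theorem. In polar coordinates $Z=re^{i\vartheta}$ the measure is $dr\,d\vartheta/\sin\vartheta$.

Write $\zeta=\sigma(1-\sigma)$ with $s=\re\sigma\ge\frac12$. Then $s-1$ has the sign of $(\im\zeta)^2-\re\zeta$. The radial fundamental solution is $G=\frac1{2\pi}Q_{\sigma-1}(\cosh d)$, where $Q$ is the Legendre function and $\cosh d=(1+r^2)/2y$. It has a logarithmic pole at $i$, and away from $i$
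\[
G=c_\sigma(2\cosh d)^{-\sigma}\big(1+O(\cosh^{-2}d)\big).
\]
If $s>1$ we take $K=G$. If $s<1$ we take $K=G-c_\sigma(y/r^2)^\sigma$; the subtracted term is a smooth solution of $(\Delta+\zeta)\psi=0$. Away from $i$ we then have $|K|\le Cr^{-s}(1+r)^{-2}\sin^s\vartheta$. In both cases the integral is finite.

For $\zeta=0$ take
\[
K=\frac1{2\pi}\re\Big(\ln\frac{Z+i}{Z-i}-\frac{2i}{Z+i}\Big),\qquad |\nabla K|=\frac{2y}{\pi|Z+i|^2|Z-i|}.
\]
Now $\int|\nabla K|\,dz\,dy/y<\infty$. So \eqref{conv}, with the differential taken under the integral sign, defines a bounded closed $1$-form with divergence $f$. We let $\psi$ be its primitive.
\end{proof}

Fix $\omega=\frac23\lambda^{-1/2}$ and $\alpha\in(0,1)$. Let $C^\alpha$ and $C^{2,\alpha}$ be the uniform parabolic H\"older spaces of functions on $\HH\times\R$ with period $2\pi/\omega$ in $\tau$.

\begin{lemma}\label{lem-par}
The operator $\lambda\partial_\tau-\Delta-\lambda:C^{2,\alpha}\to C^\alpha$ has a bounded right inverse. The equation $\lambda\psi_\tau-\Delta\psi=f$ has a periodic solution, linear in $f$ modulo constants, with $\|(\psi_\tau,\nabla\psi,\nabla^2\psi)\|_{C^\alpha}\le C\|f\|_{C^\alpha}$.
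\end{lemma}

\begin{proof}
By the maximum principle and Schauder theory, $\lambda\partial_\tau-\Delta+1$ is an isomorphism. It commutes with the projections on the Fourier modes $e^{ij\omega\tau}$. If $\psi$ has only modes $|j|>J$, it is the convolution of $\psi_\tau$ with $\sum_{|j|>J}e^{ij\omega\tau}/(ij\omega)$, so $\|\psi\|_{C^\alpha}\le CJ^{-1/2}\|\psi\|_{C^{2,\alpha}}$. For large $J$, both operators are therefore invertible on these modes by a Neumann series.

On each remaining mode we use Lemma \ref{lem-ell} and elliptic Schauder estimates. For the first operator $\zeta=\lambda(1-ij\omega)$, and $(\im\zeta)^2=\frac49j^2\lambda\neq\lambda$. For the second $\zeta=-ij\lambda\omega$, and the case $j=0$ is the second part of Lemma \ref{lem-ell}. Finally we take real parts.
\end{proof}

\begin{prop}\label{prop-U}
For every small $\e>0$, equation \eqref{U} has a solution, periodic in $\tau$, such that $U-1$ and each of its derivatives are uniformly $O(\e)$. Moreover there are $D,\e_1>0$ with the following property. If $\mathcal B\subset\HH$ is a ball of radius $D$, $\tau\in\R$ and
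\be\label{close}
\|\ln w-\ln V(\cdot,\tau)\|_{C^2(\mathcal B)}<\e_1,
\ee
then $R_w\asymp e^\tau$ on $\mathcal B$, and $w$ does not satisfy \eqref{S} on $\mathcal B$.
\end{prop}

\begin{proof}
Let $\zeta=\lambda(1-i\omega)=\sigma(1-\sigma)$, with $\frac12<\re\sigma<1$. With $K_{\sigma-1/2}$ the modified Bessel function,
\[
\Psi_0=\sqrt y\,K_{\sigma-1/2}(y)\cos z
\]
solves $(\Delta+\zeta)\Psi_0=0$, and $|\Psi_0|\le C\min(y^{1-\re\sigma},e^{-y})$. Let $\psi_0=\re(e^{i\omega\tau}\Psi_0)$. Let $Y_1,Y_2,Y_3$ be a basis of Killing fields and $\mathcal B_0$ the unit ball about $i$.

\begin{claim}\label{claim-ind}
For each $\tau$, the five functions $1$, $\partial_\tau\psi_0$, $Y_l\psi_0$ are linearly independent on $\mathcal B_0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-ind}]
A relation has the form $b+\re\Xi=0$, with $\Xi=e^{i\omega\tau}(ia\Psi_0+Y\Psi_0)$ and $a,b$ real. By analyticity it holds on $\HH$. The functions $b,\Xi,\bar\Xi$ belong to three different eigenvalues of $\Delta$, so $b=0$ and $\Xi=0$. Hence the $z$-component of $Y$ vanishes on all the lines $\cos z=0$. This component has the form $c_0+c_1z+c_2(z^2-y^2)$, and $c_0,c_1,c_2$ determine $Y$. So $Y=0$, and then $a=0$.
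\end{proof}

For $L>1$ the series $\Psi(Z)=\sum_{j\in\mathbb Z}\Psi_0(L^jZ)$ is a bounded solution of $(\Delta+\zeta)\Psi=0$. Let $\psi=\re(e^{i\omega\tau}\Psi)$, and let $\Gamma$ be the set of isometries $Z\mapsto L^j(Z+2\pi l)$, $j,l\in\mathbb Z$. As $L\to\infty$ we have $\Psi\circ\iota\to\Psi_0$ in $C^1(\mathcal B_0)$, uniformly in $\iota\in\Gamma$. We fix $L$ so large that the Gram determinant in $L^2(\mathcal B_0)$ of the five functions in the claim, with $\psi\circ\iota$ in place of $\psi_0$, has a positive lower bound independent of $\iota$ and $\tau$. We then fix $D$ so that every ball of radius $D$ contains some $\iota(\mathcal B_0)$.

Equation \eqref{U} says that $(\lambda\partial_\tau-\Delta-\lambda)(U-1)=\mathcal N(U)$, where
\[
\mathcal N(U)=\lambda(1-U^{p-1})U_\tau+\frac\lambda{p-1}\big(U^p-1-p(U-1)\big).
\]
This is a smooth map from a neighborhood of $1$ in $C^{2,\alpha}$ to $C^\alpha$, and it vanishes to second order at $1$. Let $\mathcal R$ be the right inverse in Lemma \ref{lem-par}. Then $f\mapsto\mathcal N(1+\e\psi+\mathcal Rf)$ is a contraction of a ball of radius $C\e^2$. We obtain a solution $U=1+\e\psi+O(\e^2)$ in $C^{2,\alpha}$. Schauder estimates bound its higher derivatives.

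The lower bound on the Gram determinant persists for $\e^{-1}\ln U\circ\iota$. By \eqref{YF}, $R_V$ is a positive constant times $e^\tau\big(\frac1{p-1}-\partial_\tau\ln U\big)$. So for fixed $\e$ the functions $1$, $e^{-\tau}R_V\circ\iota$, $Y_l\ln(V\circ\iota)$ are bounded, and their Gram determinant is bounded below uniformly in $\iota$ and $\tau$. The same then holds for any $w$ satisfying \eqref{close} with $\e_1$ small, and this excludes \eqref{S}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-breather}]
For $n\ge5$ take $g=V^{p-1}\hat g$ and $\Lambda=e^{2\pi/\omega}$. Then $R\asymp|\Rm|\asymp|t|^{-1}$. So a non-flat blow-up limit is locally homothetic to $w^{p-1}\hat g$, where $w$ is a time slice of a limit of translates of $U$. By Proposition \ref{prop-U} and Lemma \ref{lem-S} it is not a soliton.

For $n=4$ let $\hat g$ be the product of $\HH$ with a round $2$-sphere of radius less than $1$. Equations \eqref{V} and \eqref{U} hold with $\lambda=R_{\hat g}/3$, and the proof of Proposition \ref{prop-U} works for every $\lambda>0$. The Weyl tensor of $\hat g$ has constant non-zero norm. Hence local conformal fields are Killing, and so are sums of Killing fields of the factors. Thus \eqref{sol} on an open set again implies \eqref{S} on $\HH$, by analyticity.
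\end{proof}

We need one more function. Let $q=-V_\tau$, so that $q\asymp V$ and $\nabla\ln q=O(\e)$. Define
\[
\mathcal Lf=\lambda U^{p-1}f_\tau-\Delta f-2\nabla\ln q\cdot\nabla f .
\]

\begin{lemma}\label{lem-h}
For small $\e>0$ and $\kappa\ge0$ there is a smooth function $h(x,\tau)$ with $\mathcal Lh=-\kappa|\nabla h|^2$. Its first and second derivatives in $(x,\tau)$ are uniformly bounded, and
\be\label{hy}
|\nabla(h-\ln y)|+|\Delta(h-\ln y)|\le C(\e+\kappa).
\ee
\end{lemma}

\begin{proof}
With $h=\ln y-\tau/\lambda+\tilde h$ the equation becomes
\[
\lambda\tilde h_\tau-\Delta\tilde h=\lambda(1-U^{p-1})h_\tau+2\nabla\ln q\cdot\nabla h-\kappa|\nabla h|^2 .
\]
On the unit ball of the norm $\|(\tilde h_\tau,\nabla\tilde h,\nabla^2\tilde h)\|_{C^\alpha}$, the right side has size and Lipschitz constant $O(\e+\kappa)$. Lemma \ref{lem-par} and the contraction principle give $\tilde h$. Local Schauder estimates, applied after subtracting a constant, bound the remaining derivatives.
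\end{proof}

When $k=0$ we take for $U$ a Fowler solution: a non-constant stationary solution of \eqref{U}, periodic in $\ln y$, with $U-1=O(\e)$. It exists because $U=1$ is a center of this Hamiltonian ODE. We set $\kappa=0$ and define $h$ by $yh_y=U^{-2}$. Then Lemma \ref{lem-h} holds. So does Proposition \ref{prop-U} with $D=1$, except for the assertion about \eqref{S}.

\section{Barrier construction in the outer region}\label{sec-outer}

We fix $\e$, small depending on $n$, and introduce a large parameter $H$. In this section and the next, constants $c,C$ do not depend on $H$. Define
\[
\begin{array}{llll}
\theta(h)=h^{-1/\gamma},&\kappa=0,&a=\gamma/(1+\gamma)&\text{if }\gamma>0,\\[2pt]
\theta(h)=e^{-\kappa h},&\kappa=H^{-2},&a=1&\text{if }\gamma=0,
\end{array}
\]
and let $\delta=-\theta'>0$. On $\{h>0\}$ put $\xi(x,\tau)=e^{-\tau}/\delta(h(x,\tau))$, and let
\[
\mathcal U=\{(x,\tau):\ h>0,\ \tau\ge\tau_*,\ \xi\ge H/4\}.
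\]
We choose $\tau_*>0$ so large that, whenever $\delta(h)\le e^{-\tau_*}$ or $\theta(h)\le e^{-\tau_*}$, we have $h>1$ and
\be\label{slow}
\delta\le H^{-2}\theta,\qquad |\delta'|,\,|\delta''|\le H^{-2}\delta .
\ee
In particular \eqref{slow} holds on $\mathcal U$, and $\xi$ decreases in $\tau$ there. So for fixed $x$ the set $\{\tau:(x,\tau)\in\mathcal U\}$ is empty or an interval starting at $\tau_*$.

We describe the barriers by the time at which they take the value $V(x,\tau)$:
\be\label{Theta}
w^\pm_{\rm out}\big(x,\Theta^\pm(x,\tau)\big)=V(x,\tau),\qquad
\Theta^\pm=-e^{-\tau}-\theta(h)\pm A\,\delta(h)\,\xi^{-a}.
\ee

\begin{prop}\label{prop-outer}
There is $A>0$ such that, for all large $H$, on $\mathcal U$ we have $A\xi^{-a}\le1$,
\be\label{Tder}
\Theta^\pm_\tau=e^{-\tau}\big(1+O(\xi^{-1})\big),\qquad|\nabla\Theta^\pm|\le Ce^{-\tau}\xi^{-1},
\ee
and $B[w^+_{\rm out}]>0>B[w^-_{\rm out}]$.
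\end{prop}

\begin{proof}
Write $\Theta^\pm=-e^{-\tau}+F$, and let $E=\delta\xi^{-a}=\delta^{1+a}e^{a\tau}$. If $A\xi^{-a}\le1$, the first and second derivatives of $F$ are bounded by $C\delta$, with $C$ independent of $A$. This gives \eqref{Tder}.

If $w(x,\Theta)=V(x,\tau)$, then $w_t=-q/\Theta_\tau$, and the gradient at fixed $t$ is $\nabla-(\nabla\Theta/\Theta_\tau)\partial_\tau$. Applying it twice we get
\[
\Delta w=\Delta V+\frac q{\Theta_\tau}\Big[\Delta\Theta+2\nabla\ln\frac q{\Theta_\tau}\cdot\nabla\Theta-\Big(\ln\frac q{\Theta_\tau}\Big)_{\!\tau}\frac{|\nabla\Theta|^2}{\Theta_\tau}\Big].
\]
Also $\Delta V-\mu\nu V=-\lambda U^{p-1}q$ and $(w^p)_t=-\lambda U^{p-1}e^{-\tau}q/\Theta_\tau$. Therefore
\[
\frac{\Theta_\tau}q\,B[w]=\mathcal LF+\frac{2\nabla F_\tau\cdot\nabla F}{\Theta_\tau}+\Big(\ln\frac q{\Theta_\tau}\Big)_{\!\tau}\frac{|\nabla F|^2}{\Theta_\tau}
=\mathcal LF+O(\delta/\xi).
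\]
Here $\delta/\xi\le E$. By Lemma \ref{lem-h}, $\mathcal L\theta(h)=-(\theta''+\kappa\theta')|\nabla h|^2$. This vanishes if $\gamma=0$. If $\gamma>0$ it is $O(\delta^{1+a})=O(E)$, by the choice of $a$. Finally \eqref{slow} gives $\mathcal LE=(a\lambda U^{p-1}+O(H^{-2}))E\ge\frac12a\lambda E$. Hence
\[
\pm\frac{\Theta^\pm_\tau}q\,B[w^\pm_{\rm out}]\ge\big(\tfrac12a\lambda A-C\big)E .
\]
We choose $A$ to make this positive, and then $H$ so that $A(H/4)^{-a}\le1$.
\end{proof}

Next we locate the outer region in the original time. For $t_0:=-\frac12e^{-\tau_*}\le t<0$ define $h_0(t)$ by $\theta(h_0)=-t$, and set
\[
\delta_0=\delta(h_0),\qquad\tau_0=-\ln\delta_0,\qquad\eta(x,t)=h(x,\tau_0(t))-h_0(t).
\]
Then $\delta_0$ is a constant multiple of $|t|^{1+\gamma}$, and $\dot h_0=1/\delta_0$. By \eqref{slow},
\be\label{eta}
\delta_0\le H^{-2}|t|,\qquad0<\delta_0\dot\tau_0\le H^{-2},\qquad\tfrac12\le-\delta_0\eta_t\le2 .
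\ee

\begin{lemma}\label{lem-loc}
If $\eta(x,t)\ge H$, then $\Theta^\pm(x,\tau)=t$ has a unique solution $\tau^\pm(x,t)$ with $(x,\tau^\pm)\in\mathcal U$. We have
\[
\tfrac14H\delta_0\le e^{-\tau^\pm}\le2|t|,\quad 0<\tau^--\tau^+\le\frac CH,\quad|\nabla\tau^\pm|\le\frac CH,\quad\tfrac12\le-\partial_te^{-\tau^\pm}\le2 .
\]
If also $\eta\le3H$, then $e^{-\tau^\pm}\le5H\delta_0$. If $\gamma>0$, then $\tau^--\tau^+$, $\nabla\tau^\pm$ and $\delta_0e^{\tau^\pm}$ tend to $0$ as $\eta\to\infty$ and $t\to0$.
\end{lemma}

\begin{proof}
Let $e^{-\bar\tau}=H\delta_0/4$. Since $h_\tau$ is bounded, $h(x,\bar\tau)\ge h_0+H-C\ln H\ge h_0+\frac34H$. At $(x,\bar\tau)$ we thus have $\delta\le\delta_0$, so this point is in $\mathcal U$. By \eqref{slow} we also have $\theta\le-t-\frac12H\delta_0$ there. Hence
\[
\Theta^\pm(x,\bar\tau)\ge t+\tfrac14H\delta_0-\delta_0>t .
\]
On the other hand $\Theta^\pm<-\frac12e^{-\tau}$ on $\mathcal U$, so $\Theta^\pm(x,\tau_*)<t$. This gives $\tau^\pm\in(\tau_*,\bar\tau)$ and the bounds for $e^{-\tau^\pm}$. The other three estimates follow from \eqref{Tder} and $0<\Theta^+-\Theta^-\le2e^{-\tau}/\xi$.

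Suppose $\eta\le3H$. At $e^{-\tau}=5H\delta_0$ we have $h_0\le h\le h_0+4H$, so $\theta\ge-t-4H\delta_0$ and $\Theta^\pm\le t-H\delta_0+\delta_0<t$. This proves the upper bound.

If $\gamma>0$, then $\delta'/\delta$ and $\delta/\theta$ tend to $0$ as $h\to\infty$. So the first argument applies with any $H'\ge H$ in place of $H$ once $t$ is close to $0$. This proves the last assertion.
\end{proof}

Let $w_0(t)=(H\delta_0)^{1/(p-1)}$. It follows that on $\{\eta\ge H\}$ we have $w^-_{\rm out}<w^+_{\rm out}$, and that $w=w^\pm_{\rm out}$ satisfies
\be\label{out}
|(w^p)_t|+|\nabla w|\le Cw,\qquad w\ge w_0/C_0,\qquad w\le C_0w_0\ \text{ if }\eta\le3H,
\ee
with $C_0\ge1$ independent of $H$.

\section{The inner region and the construction of super and sub-solutions}\label{sec-inner}

Let $c_1=e^{-2\mu}/(3C_0)$. For a constant $M\ge1$ define
\[
w^-_{\rm in}=c_1w_0\,e^{2\mu(\eta-H)},\qquad
w^+_{\rm in}=3C_0w_0\min\big(e^{(\eta-H)/H^2},\,Me^{\frac34\mu(\eta-H)}\big).
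\]

\begin{prop}\label{prop-inner}
If $H$ is large and $M=M(H)$ is large, then $w^-_{\rm in}$ is a subsolution and $w^+_{\rm in}$ is a supersolution of \eqref{B} on $\{\eta\le2H\}$.
\end{prop}

\begin{proof}
Let $w$ be a positive constant multiple of $w_0e^{b\eta}$, with $0<b\le2\mu$. By \eqref{hy},
\[
\frac{B[w]}w=(\mu-b)(\nu+b)+O(\e+\kappa)-p\,w^{p-1}\Big(b|\eta_t|+\frac{\dot\tau_0}{p-1}\Big).
\]
This is negative for $b=2\mu$.

For the first function in the minimum, $b=H^{-2}$ and $w^{p-1}\le CH\delta_0$. By \eqref{eta} the last term is $O(1/H)$, so $B[w]>0$. For the second, $b=\frac34\mu$. It matters only where it is at most twice the first. On that set $\eta\to-\infty$ uniformly as $M\to\infty$, so $w^{p-1}/\delta_0\to0$ and again $B[w]>0$.
\end{proof}

To make the barriers cross, we bend the outer ones near $\eta=H$. Let
\[
G^+=1+3C_0^2\,e^{H-\eta},\qquad G^-=1-\Big(1-\frac{c_1}{2C_0}\Big)e^{H-\eta}.
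\]

\begin{lemma}\label{lem-bend}
For large $H$ we have $\pm B[G^\pm w^\pm_{\rm out}]>0$ on $\{\eta\ge H\}$.
\end{lemma}

\begin{proof}
There $G=G^\pm$ lies between positive constants independent of $H$, and $G_t=(G-1)|\eta_t|$. By \eqref{out}, with $w=w^\pm_{\rm out}$,
\begin{align*}
B[Gw]-G\,B[w]&=w^p(G^p)_t+(G^p-G)(w^p)_t-2\nabla w\cdot\nabla G-w\Delta G\\
&=(G-1)\,w\,\big(p\,G^{p-1}w^{p-1}|\eta_t|+O(1)\big).
\end{align*}
Since $w^{p-1}|\eta_t|\ge cH$, this has the sign of $G-1$.
\end{proof}

We now define
\[
w^+=\begin{cases}w^+_{\rm in}&\eta\le H,\\ \min(w^+_{\rm in},G^+w^+_{\rm out})&H\le\eta\le2H,\\ G^+w^+_{\rm out}&\eta\ge2H,\end{cases}
\]
\[
w^-=\begin{cases}w^-_{\rm in}&\eta\le H,\\ \max(w^-_{\rm in},G^-w^-_{\rm out})&H\le\eta\le H+1,\\ G^-w^-_{\rm out}&\eta\ge H+1.\end{cases}
\]
By \eqref{out}, the minimum and the maximum are attained strictly by the inner function at $\eta=H$, and strictly by the outer function at the other end of the overlap. So $w^+$ is a supersolution and $w^-$ is a subsolution. The same bounds give $w^-\le w^+$.

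\begin{prop}\label{prop-v}
There is a smooth positive $O(n-k)$-invariant solution $v$ of \eqref{FDE} on $\R^n\times(t_0,0)$ such that
\be\label{trap}
w^-\le y^\mu v\le w^+,\qquad v_t\le\frac v{(p-1)(t-t_0)} .
\ee
\end{prop}

\begin{proof}
Let $v^\pm=y^{-\mu}w^\pm$. Locally $v^\pm=O(y^{-\mu})$, while $(v^\pm)^p$ and its time derivative are $O(y^{-\mu-2})$. Since $\mu+2<n-k$, cutting off near $y=0$ shows that $v^+$ and $v^-$ are a super and a subsolution on all of $\R^n$ in the sense of distributions. By \eqref{hy}, $v^-$ is locally bounded.

By Herrero and Pierre \cite{HP}, the equation $(v^p)_t=\Delta_{\R^n}v$ has a unique solution with $(v^p)_t\in L^1_{\rm loc}$ for any non-negative locally bounded initial data, without any condition at infinity. Their uniqueness proof, which rests on Kato's inequality, also compares sub- and supersolutions in this class. Let $v$ be the solution with initial data $v^-(\cdot,t_0)$. It is invariant, locally bounded \cite{BV}, and lies between $v^-$ and $v^+$.

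The second inequality in \eqref{trap} is the B\'enilan--Crandall estimate (see \cite{BF}). It gives $\Delta_{\R^n}v\le Cv$ locally. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, $v$ is locally bounded below, and hence smooth.
\end{proof}

\section{Asymptotic shape of the singularity and geometric properties}\label{sec-shape}

Let $g(t)=v^{p-1}\delta_{ij}$ and $w=y^\mu v$. Given $(x,t)$, put $x^*=x$ if $\eta(x,t)\ge\frac52H$. Otherwise let $x^*$ be a point with the same $z$ and with $\eta(x^*,t)=\frac52H$; it exists because $y\eta_y\ge\frac23$. We call these the {\em outer} and {\em inner} cases. Set
\[
\ell=y(x^*),\qquad\varsigma=e^{-\tau^+(x^*,t)},\qquad
\tilde v(X,s)=\varsigma^{-\frac1{p-1}}\ell^\mu\,v\big((0,z)+\ell X,\ t+\varsigma s\big).
\]
Then $\tilde v$ solves \eqref{FDE} and represents the metric $\varsigma^{-1}g$. In the outer case let $\mathcal O$ be the invariant set lying over the ball of radius $D+1$ in $\HH$ about the image of $x^*$. In the inner case let $\mathcal O$ be the Euclidean ball $\{|X|<e^{D+2}\}$, which contains that set and the image of $x$.

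\begin{prop}\label{prop-shape}
Fix $H$ large. For $t$ close to $0$ and all $x$, the following hold with constants independent of $(x,t)$.
\begin{enumerate}
\item[(a)] On the ball of radius $D$ about $x^*$, $\|\ln w(\cdot,t)-\ln V(\cdot,\tau^+(x^*,t))\|_{C^2}\le\e_1/2$.
\item[(b)] The function $\ln\tilde v$ and all its derivatives are bounded on $\mathcal O\times[-c,0]$.
\item[(c)] $R(x,t)\ge c/\varsigma$.
\end{enumerate}
\end{prop}

\begin{proof}
On the ball of radius $D+2$ about $x^*$ we have $\eta\ge2H$ throughout $[t-\varsigma,t]$. By Lemma \ref{lem-loc} and \eqref{trap}, $w^{p-1}\asymp\varsigma$ there, uniformly in $H$. The Krylov--Safonov and Schauder estimates then bound all derivatives of $\ln\tilde v$ on a smaller cylinder, uniformly in $H$. At time $t$ we have $\tau^\pm=\tau^+(x^*,t)+O(1/H)$ and $G^\pm=1+O(e^{-H})$ on this ball. Interpolation gives (a) for large $H$. This also proves (b) and (c) in the outer case.

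From now on $H$ is fixed and constants may depend on it. In the inner case $\varsigma\asymp\delta_0$. On $\{|X|\le3e^{D+2}\}$, for times in $[t-\delta_0(t),t]$, \eqref{hy} and \eqref{eta} give
\[
\eta\le\tfrac52H+C(D)+\tfrac23\ln|X'| .
\]
The form of $w^+$ yields $\tilde v\le C|X'|^{-\mu/2}$, that is, $\tilde v^{p+1}\le C|X'|^{-n/2}$. As $n/2<n-k$, the time slices of $\tilde v$ are bounded in $L^{r}$ for some $r>p+1$. For such $r$, the local smoothing estimate \cite{BV} bounds a solution on a smaller ball at later times in terms of its initial $L^r$ norm. Thus $\tilde v\le C$ on $\{|X|\le2e^{D+2}\}\times[-c,0]$.

By \eqref{trap} we have $\Delta_{\R^n}\tilde v\le C\tilde v$ there, and $\tilde v\ge c$ near the image of $x^*$. The weak Harnack inequality bounds $\tilde v$ from below, and interior estimates give (b).

If (c) failed along a sequence with $t_j\to0$, the functions $\tilde v$ would subconverge on $\mathcal O\times[-c,0]$. By \eqref{trap} the limit has $R\ge0$, and $R=0$ at an interior point at $s=0$. Since $R_t=(n-1)\Delta_gR+R^2$ under \eqref{YF}, the strong maximum principle gives $R\equiv0$. This contradicts (a) and Proposition \ref{prop-U}.
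\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-no}]
We restrict $g(t)$ to times close to $0$ and translate time at the end. By (b), the $g(t)$-ball of radius $c\sqrt\varsigma$ about $x$ is relatively compact. On it the injectivity radius is at least $c\sqrt\varsigma$ and $|\nabla^j\Rm|\le C_j\varsigma^{-1-j/2}$. Since $\varsigma\ge c\delta_0(t)$, each $g(t)$ is complete and has bounded geometry. Together with (c) this gives (i). Since $\inf_x\varsigma\asymp\delta_0\asymp|t|^{1+\gamma}$, it also gives (ii).

Suppose that a non-flat blow-up limit is a soliton. By (i) it has a point $o$ where $R>0$. Form $\tilde v_j$ and $\varsigma_j$ at $(\Phi_j(o),t_j)$. Since $R\asymp1/\varsigma$, we have $Q_j\varsigma_j\asymp1$. Along a subsequence we stay in one of the two cases, and $\tilde v_j$ converges smoothly to a positive solution $v_\infty$ on $\mathcal O\times[-c,0]$. A neighborhood of $o$ is homothetic to an open subset of $(\mathcal O,v_\infty^{p-1}(\cdot,0)\delta_{ij})$.

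By Lemma \ref{lem-S}, $w_\infty=y^\mu v_\infty(\cdot,0)$ satisfies \eqref{S} wherever it is defined. But by (a), if we undo the $j$-th rescaling for large $j$, then $w_\infty$ satisfies \eqref{close} on a ball of radius $D$. This contradicts Proposition \ref{prop-U}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rot}]
Take $k=0$. Properties (i) and (ii) follow as above. At each time $w\asymp1$ for large $y$, so the volume growth is linear. The Killing fields are now $Y=b\,y\partial_y$. Consider a non-flat blow-up limit, and let $x_j=\Phi_j(o)$ as above. By the last part of Lemma \ref{lem-loc}, the error in Proposition \ref{prop-shape}(a) tends to $0$, and $\varsigma/\delta_0\to\infty$, as $\eta\to\infty$ and $t\to0$.

If $\eta(x_j,t_j)\to\infty$ along a subsequence, then $w_\infty$ is a multiple of a translate of $U$. Its scalar curvature is positive, while $Y\ln w_\infty$ has zeros. So \eqref{S} fails with $\rho=0$, and the limit is not a steady soliton. This case cannot occur when $Q_j=\sup|\Rm|\asymp1/\delta_0$.

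Otherwise $\eta(x_j,t_j)$ is bounded above, and by Proposition \ref{prop-shape} we obtain a limit $v_\infty$ on all of $\R^n$, with $R>0$. As $y\to\infty$ we have $R\to0$, while $y\partial_y\ln w_\infty$ approaches a non-constant periodic function of $\ln y$. So \eqref{S} would force $b=0$, and then $R\equiv\rho=0$, which is false. By Lemma \ref{lem-S} the limit is not a soliton.
\end{proof}

\section{Proof of Theorem \ref{thm-yes}}\label{sec-yes}

In this section $\nabla$, $\Delta$, balls and integrals refer to the background metric. We write \eqref{FDE} as $u_t=-Pv$, where $u=v^p$ and $P=-\Delta+b$ is the conformal Laplacian. We put $m=1/p$.

\subsection{Reduction to a solution which vanishes}
The maximum principle gives $R\ge-C$. Hence $e^{-Ct}v$ is non-increasing, $v\le C$, and $\Delta v\le Cv$. On compact time intervals $v$ is bounded below and has bounded derivatives. If $v$ were bounded below up to time $T$, parabolic estimates would bound the curvature. So $v(x_j,t_j)\to0$ along a sequence with $t_j\to T$.

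By the weak Harnack inequality, $v(\cdot,t_j)\to0$ in $L^1(B(x_j,r))$ for every $r$. Also $|\frac d{dt}\int u\,\zeta|\le C\int|P\zeta|$ for test functions $\zeta$. Consequently a pointed limit of $(M,g_0,v,x_j)$ is a positive solution on $[0,T)$ with $u\to0$ in $L^1_{\rm loc}$ as $t\to T$. It satisfies the same bounds and \eqref{subexp}. Its blow-up limits are blow-up limits of the original flow, by a diagonal argument. We may therefore assume that $u\to0$.

Define
\[
W(\cdot,t)=\int_t^Tv\,ds,\qquad\text{so that}\qquad PW=u,\quad W_t=-v .
\]
We have $W(\cdot,0)\asymp1$ and $PW(\cdot,0)=1$. Replacing the background by $W(\cdot,0)^{p-1}g_0$, we may assume that $b\ge c>0$. The almost monotonicity of $v$ gives, for $s<t$,
\be\label{vW}
v(t)\le\frac{C\,W(s)}{t-s},\qquad W(t)\le C(T-t)\,v(t).
\ee
By the maximum principle $\sup v^{p-1}$ decreases at a definite rate. As $v>0$ until time $T$,
\be\label{supv}
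\sup v^{p-1}(\cdot,t)\ge c\,(T-t).
\ee

For $a\le T/4$, the {\em normalization at scale $a$} replaces $v$ by $a^{-1/(p-1)}v(\cdot,T+at)$, $t\in[-4,0)$. It preserves the equation, \eqref{vW} and \eqref{supv}. We may also dilate a ball of radius $r\le1$ to unit size and multiply $v$ and $W$ by $r^\mu$. This preserves the equation, \eqref{vW} and $\int W^{p+1}$.

\begin{lemma}\label{lem-eps}
There is $\e_0>0$ with the following property. Suppose that $v$ is normalized, $r\le1$, and $\beta^{p+1}:=\int_{B(x,r)}W(-4)^{p+1}\le\e_0$. Then $v+W\le C\beta r^{-\mu}$ on $B(x,r/2)\times[-\frac{13}4,0)$.
\end{lemma}

\begin{proof}
We may take $r=1$. For $K\le1$ let $s_j=-\frac72-2^{-j-1}$, $B_j=B(x,\frac12+2^{-j-1})$ and
\[
Z_j=\big(W(s_j)-K(1-2^{-j})\big)_+,\qquad a_j=K^{-p-1}\int_{B_j}Z_j^{p+1}.
\]
We have $Z_{j+1}\le Z_j$. On $\{Z_{j+1}>0\}$ we have $Z_j\ge2^{-j-1}K$, so by \eqref{vW}
\[
-\Delta W(s_{j+1})\le C^{j+1}W(s_j)^p\le C^{j+1}Z_j^p ,
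\]
with a larger $C$ in the last step. Test this with $Z_{j+1}$ times the square of a cutoff and use the Sobolev inequality. This gives $a_{j+1}^{2/(p+1)}\le C^{j+1}a_j$. Hence $a_j\to0$ if $a_0$ is below a fixed constant. This holds for $K=C\beta$, and $K\le1$ if $\e_0$ is small. So $W(-\frac72)\le C\beta$ on $B(x,\frac12)$, and \eqref{vW} bounds $v$.
\end{proof}

Lemma \ref{lem-eps} and \eqref{supv} show that $\beta$ cannot be small on all unit balls. With \eqref{vW} this gives, in the original variables,
\be\label{Jlow}
\sup_x\int_{B(x,1)}uW\ge c\,(T-t)^{\frac2{1-m}} .
\ee

\subsection{A localized monotonicity formula}
For $x_0\in M$ and small $\e>0$ let $\chi=e^{-\e d(x_0,\cdot)}$. By \eqref{subexp}, $\int\chi\le C_\e$ independently of $x_0$. This is the only use of \eqref{subexp}. All other constants below are independent of $\e$. Set
\[
I=\int\chi\,uv,\qquad J=\int\chi\,uW,\qquad\varrho=\frac IJ,\qquad f=v-\varrho W,
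\]
and write $\|f\|^2=\int\chi(|\nabla f|^2+bf^2)$. On an open set where $f=0$ we have $Pv=\varrho v^p$, so the scalar curvature is constant there.

\begin{prop}\label{prop-mono}
For small $\e$ we have $|(\ln J)'|\le3\varrho+\|f\|^2/I$ and
\be\label{mono}
\frac d{dt}\,\ln\frac I{J^{(1+m-\e)/2}}\le-\frac\e2\,\varrho-\frac{\|f\|^2}{2I}.
\ee
\end{prop}

\begin{proof}
Let $[f_1,f_2]=\int\chi f_1Pf_2$. Since $|\nabla\chi|\le\e\chi$ and $b\ge c$, this differs from the inner product of the norm $\|\cdot\|$ by at most $C\e\|f_1\|\|f_2\|$. We have $I=[v,W]$, $J=[W,W]$ and $[f,W]=0$. Therefore
\[
\mathcal E:=\frac{[W,f]}J\quad\text{satisfies}\quad|\mathcal E|\le\frac{C\e\|f\|}{\sqrt J}\le C\e^2\varrho+\frac{\|f\|^2}{4I}.
\]
The equation gives $I'=-(1+m)[v,v]$ and $J'=-[v,W]-[W,v]$. Substituting $v=f+\varrho W$ we find
\[
(\ln I)'=-(1+m)\Big(\varrho+\mathcal E+\frac{[f,f]}I\Big),\qquad(\ln J)'=-2\varrho-\mathcal E .
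\]
So the left side of \eqref{mono} equals $-\e\varrho-\frac12(1+m+\e)\mathcal E-(1+m)[f,f]/I$. Both claims follow.
\end{proof}

The logarithm in \eqref{mono} equals $\ln\varrho+\frac12(1-m+\e)\ln J$, and it is at most $C_\e$ at $t=0$. By \eqref{vW}, $\varrho\ge c/(T-t)$. Given $t_1$, we use \eqref{Jlow} to choose $x_0$ so that the logarithm is at least $-C-\frac\e{1-m}|\ln(T-t_1)|$ at time $t_1$. For $t_1$ close enough to $T$, depending on $\e$, we conclude that
\[
\int_0^{t_1}\Big(\varrho+\frac{\|f\|^2}{\e I}\Big)dt\le C\,|\ln(T-t_1)| .
\]
Hence there is an interval $[T-4a,T-a]$, with $a\le\e$, on which this integral is at most $C$.

Normalize at scale $a$; the integral is unchanged. By Proposition \ref{prop-mono}, all values of $J$ on $[-4,-1]$ are comparable to $J_0:=J(-4)$. There is also a time $t_*\in[-3,-2]$ at which
\be\label{good}
\varrho\asymp1,\qquad\|f\|^2\le C\e J_0 .
\ee
From now on, functions without an argument are taken at $t_*$. By \eqref{vW},
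\be\label{mass}
\|W\|^2+\int\chi\,W(-4)^{p+1}\le CJ_0,\qquad\int\chi\,W^{p+1}\ge cJ(-1)\ge cJ_0 .
\ee
Since $PW=u$ and $W>0$, we have $\int\phi^2u/W\le\int(|\nabla\phi|^2+b\phi^2)$ for all $\phi\in H^1$. Taking $\phi=f\sqrt\chi$ and using $u\ge cW^p$ we get
\be\label{diss}
\int\chi\,\Big(\frac vW-\varrho\Big)^2W^{p+1}\le C\e J_0 .
\ee

\subsection{Choice of the blow-up points}
We have no upper bound for $J_0$, and $W$ may concentrate at many points and scales. We find a good place by counting.

Cover $M$, with bounded overlap, by the unit cubes $Q_i$ of charts with uniform bounds. We count each dyadic subcube of $Q_i$, including $Q_i$ itself, with the weight $\chi_i=\sup_{Q_i}\chi$. Fix constants $\sigma>0$ and $N$, to be chosen below. A dyadic cube $Q$ of side $\ell$ will be called
\begin{itemize}
\item {\em active} if $\inf_QW\ge\sigma^2\ell^{-\mu}$;
\item {\em massive} if $\int_QW(-4)^{p+1}>\e_0$;
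\item {\em saturated} if all its dyadic subcubes of side $2^{-N}\ell$ are massive.
\end{itemize}

\begin{claim}\label{claim-act}
For small $\sigma$, the weighted number of active cubes is at least $cJ_0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-act}]
Let $l_j=\sigma2^{j\mu}$. If $Q$ has side $2^{-j}$ and is not active, the weak Harnack inequality bounds the average of $W$ on $Q$ by $C\sigma l_j$. So $W\le l_j$ on half of $Q$. We apply the Poincar\'e inequality to $(\min(W,l_{j+1})-l_j)_+$ and use $l_j^{p-1}=\sigma^{p-1}4^j$. This gives
\[
l_j^{p+1}\,\big|Q\cap\{W>l_{j+1}\}\big|\le C\sigma^{p-1}\int_{Q\cap\{l_j<W<l_{j+1}\}}|\nabla W|^2 .
\]
If $Q$ is active, the left side is at most $C$. On $\{W\le l_1\}$ we have $W^{p+1}\le C\sigma^{p-1}W^2$. Summing over all cubes with their weights, we obtain
\[
\int\chi\,W^{p+1}\le C\sigma^{p-1}\|W\|^2+C\cdot(\text{weighted number of active cubes}).
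\]
The claim follows from \eqref{mass}.
\end{proof}

\begin{claim}\label{claim-sat}
The weighted number of saturated cubes is at most $CN2^{-nN}J_0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-sat}]
The massive subcubes of $Q_i$ form a finite tree. Its leaves are disjoint, so there are at most $L_i=\e_0^{-1}\int_{Q_i}W(-4)^{p+1}$ of them. Let $n_j$ be the number of massive cubes of generation $j$ plus the number of leaves of earlier generations. Then $n_j$ is non-decreasing and $n_j\le L_i$. If $s_j$ cubes of generation $j$ are saturated, then $n_{j+N}-n_j\ge(2^{nN}-1)s_j$. Hence $\sum_js_j\le NL_i/(2^{nN}-1)$. Multiply by $\chi_i$, sum over $i$, and use \eqref{mass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-yes}]
Fix $\sigma$ and then $N$, independently of $\e$, so that the active unsaturated cubes have weighted number at least $cJ_0$. On an active cube $\ell^{-n}\le CW^{p+1}$. Summing a geometric series gives $\sum_{Q\text{ active}}\chi_i\ell^{-n}\mathbf 1_Q\le C\chi W^{p+1}$. By \eqref{diss}, some active unsaturated cube $Q$ satisfies
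\be\label{Q}
\ell^{-n}\int_Q\Big(\frac vW-\varrho\Big)^2\le C\e .
\ee
It has a subcube of side $2^{-N}\ell$ which is not massive. Take a ball of radius comparable to $\ell$ inside this subcube and dilate it to unit size.

On the concentric ball of half the radius, for $t\in[t_*-\frac14,t_*]$, Lemma \ref{lem-eps} gives $v+W\le C$. Since $Q$ is active, \eqref{vW} gives $v(t)\ge cW(t)\ge cW(t_*)\ge c$. So the equation is uniformly parabolic there. On a smaller ball we obtain bounds for all derivatives of $v(t_*)$, and then of $W(t_*)$, independent of $\e$.

Let $\e\to0$. Along a subsequence the background metrics, $v$, $W$ and $\varrho$ converge. By \eqref{good} and \eqref{Q}, the limit satisfies $v=\varrho W$ with $\varrho>0$. Hence $Pv=\varrho v^p$, and the limit metric has constant positive scalar curvature. The original times $t_j$ satisfy $2a\le T-t_j\le3a$ and $a\to0$. This proves the first assertion.

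Suppose now that $|\nabla^j\Rm|\le C_j(T-t)^{-1-j/2}$ for all $j$. The balls just found give a lower bound for the rescaled injectivity radius at their centers. So the rescaled flows subconverge to a complete connected solution of \eqref{YF} on $[-1,0]$. At time $0$ its scalar curvature equals a constant $R_0>0$ on an open set. The function $S=R-R_0/(1-R_0t)$ solves a linear equation $S_t=(n-1)\Delta_gS+c\,S$ with smooth coefficients. By space-like unique continuation \cite{EFV}, if a solution of such an equation vanishes on an open subset of the final time slice, then it vanishes on the whole connected slice. Therefore $R\equiv R_0$ at time $0$.
\end{proof}

\end{document}
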